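\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\pp}{\mathfrak p}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\GSp}{{\rm GSp}}
\newcommand{\GU}{{\rm GU}}
\newcommand{\Res}{\mathop{\rm Res}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\noindent{\bf Proof:}}{\hfill$\Box$\vspace{2ex}}

\begin{document}

\title{Lower bounds on the number of Siegel eigensystems modulo $p$\\ and of Galois representations unramified outside $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every genus $g\geq2$, we prove that the number of systems of Hecke eigenvalues occurring in Siegel modular forms modulo $p$ of a fixed level is $p^{g^2+g+1+o(1)}$ for a set of primes $p$ of density one. Thus the exponent in Ghitza's upper bound is optimal. For a set of primes of density one we also obtain: 1) at least $p^{g^2+g+1-o(1)}$ semisimple mod $p$ Galois representations of dimension $2g+1$ that are unramified outside $p$; and 2) at least $p^{7-o(1)}$ irreducible symplectic ones of dimension $4$.
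\end{abstract}

\section{Introduction}

Fix a genus $g$ and a level $N\geq3$. For a prime $p\nmid N$, let $\NN(g,N,p)$ denote the number of systems of Hecke eigenvalues, away from $Np$, that occur in Siegel modular forms over $\overline\F_p$ of genus $g$, principal level $N$, and arbitrary weight. Ghitza \cite{Gh1} showed that this number is finite, and in \cite{Gh2} he proved that
\begin{equation}\label{upper}
\NN(g,N,p)=O(p^{g^2+g+1}).
\end{equation}
Upper bounds for other Shimura varieties were later obtained by Reduzzi \cite{Re} and by Terakado and Yu \cite{TY}; the bound in \cite[Theorem 5.4]{TY} again has the exponent $g^2+g+1$ in the Siegel case. All of these bounds come from the dimension of a space in which every system occurs. To decide whether \eqref{upper} is optimal, one must therefore control how often different eigenforms are congruent modulo $p$.

Lower bounds have been studied for $g=1$ in level one. There the number of systems is expected to be asymptotic to $p^3/48$; see Khare \cite[\S8]{Kh2} and the computations of Centeleghe \cite{Ce}. A lower bound of order $p^2$ is due to Serre (see \cite[\S8]{Kh2}), and Citro and Ghitza \cite{CG} improved it to $p(p-1)/2$. For $g\geq2$, we know of no earlier lower bounds other than those that result from lifting elliptic modular forms.

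In this paper we show that the exponent in \eqref{upper} is the true one, in every genus $g\geq 2$, for almost all primes. Here ``almost all'' means outside a set of relative density zero in the primes.

\begin{theorem}\label{main}
Fix $g\geq2$ and $N\geq3$.
\begin{itemize}
\item[{\rm (a)}] For every $\epsilon>0$, almost all primes $p$ satisfy
\[
\NN(g,N,p)\geq\frac{p^{g^2+g+1}}{(\log p)^{g^2+g+\epsilon}}.
\]
\item[{\rm (b)}] For every $0<\delta<1$, all but $O_\delta(X^{1-\delta})$ primes $p\leq X$ satisfy
$\NN(g,N,p)\gg p^{1+(1-\delta)(g^2+g)}$.
\end{itemize}
\end{theorem}

Our argument averages over $p$. It does not treat every individual prime, and it does not remove the power of $\log p$.

The systems that we produce come from cusp forms of level one. They therefore give rise to many representations of $G_\Q={\rm Gal}(\overline\Q/\Q)$ that are ramified at no finite prime other than $p$.

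\begin{theorem}\label{galois}
Fix $g\geq2$ and $\epsilon>0$. For almost all primes $p$, there are at least $p^{g^2+g+1}/(\log p)^{g^2+g+\epsilon}$ isomorphism classes of continuous semisimple representations $G_\Q\to\GL_{2g+1}(\overline\F_p)$ unramified outside $p$.
\end{theorem}

For comparison, direct sums of characters and of odd two-dimensional representations account for only $p^{O(g)}$ such classes. In genus $2$ we can also prove irreducibility.

\begin{theorem}\label{irred}
Fix $\epsilon>0$. For almost all primes $p$, there are at least $p^7/(\log p)^{6+\epsilon}$ isomorphism classes of continuous irreducible representations $G_\Q\to\GL_4(\overline\F_p)$ that are unramified outside $p$ and preserve a symplectic form up to an odd character.
\end{theorem}

The proofs rest on two results about eigenforms in characteristic zero. From now on $g\geq2$ and $N\geq1$ are fixed, all implied constants may depend on them, and $n=2g+1$. For an integer $K\geq2$, let $\FF(K)$ be the set of cuspidal Hecke eigenforms for $\Sp_{2g}(\Z)$, up to scaling, whose weight $k=(k_1,\dots,k_g)$ satisfies
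\begin{equation}\label{weights}
K\geq k_1>k_2>\cdots>k_g\geq g+2.
\end{equation}
Put $M(K)=|\FF(K)|$. For $F\in\FF(K)$ and a prime $\ell$, let $\alpha_{F,\ell}$ be the multiset of the $n$ standard Satake parameters of $F$ at $\ell$, and let $P_{F,\ell}(T)=\prod_{\alpha\in\alpha_{F,\ell}}(T-\alpha)$.

By an {\it index} we mean a collection $\mu=(\mu_\ell)_{\ell\nmid N}$ of partitions, each with at most $n$ parts and all but finitely many empty. Writing $s_{\mu_\ell}$ for the Schur polynomial, we set
\[
m(\mu)=\prod_\ell\ell^{|\mu_\ell|},\qquad s_\mu(F)=\prod_\ell s_{\mu_\ell}(\alpha_{F,\ell}).
\]
Thus $s_\mu(F)$ is the eigenvalue on $F$ of a Hecke operator whose size is measured by $m(\mu)$. The first result says that operators of polynomial size already span the Hecke algebra of the whole family.

\begin{theorem}\label{indep}
There is a constant $B=B(g,N)$ such that the vectors $(s_\mu(F))_{m(\mu)\leq K^B}$, for $F\in\FF(K)$, are linearly independent over $\C$.
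\end{theorem}

For elliptic modular forms of a single weight, such a statement follows from Sturm's bound, because Hecke eigenvalues are Fourier coefficients. This is no longer so in higher genus, and we use Rankin--Selberg $L$-functions instead.

The second result says that congruences are rare on average. Let $\pp$ be a prime of $\overline\Q$ above $p$, and let $M_p(K)$ be the number of distinct sequences $(P_{F,\ell}\bmod\pp)_{\ell\nmid Np}$ with $F\in\FF(K)$. By Lemma \ref{integral} below, this number is well defined and independent of the choice of $\pp$.

\begin{theorem}\label{average}
We have
\[
\sum_p\bigl(M(K)-M_p(K)\bigr)\log p\ll M(K)\,K\log K,
\]
where the sum is over all primes.
\end{theorem}

In particular, if $K=o(X/\log X)$, then $M_p(K)=(1-o(1))M(K)$ for almost all primes $p$ between $X$ and $2X$. Since $M(K)\asymp K^{g^2+g}$, and each system has $\gg p$ twists, Theorem \ref{main} will follow.

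Several ingredients are taken from earlier work. The use of Rankin--Selberg $L$-functions to prove near-orthogonality in a family goes back to Duke and Kowalski \cite{DK}, and its combination with Cauchy's identity appears in work of Brumley \cite{Br} and of Brumley, Thorner, and Zaman \cite{BTZ}. Lemma \ref{edge} is a special case of Brumley's lower bounds at $s=1$. The relation between the discriminant of a ring and its number of $\overline\F_p$-points is classical, and Centeleghe \cite{Ce} used it for Hecke rings in his computations. Finally, we rely on Arthur's classification \cite{Ar}, through Theorem \ref{arthur} below; see \cite[\S1.5]{DG} for its dependence on the twisted weighted fundamental lemma.

Section 2 collects the properties of $\FF(K)$ that we need. We prove Theorem \ref{indep} in Section 3 and deduce Theorem \ref{average} in Section 4. Section 5 contains the proofs of Theorems \ref{main} and \ref{galois}, and Section 6 treats genus $2$ and proves Theorem \ref{irred}.

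\section{The family of level one eigenforms of regular weight}

Let $\Gamma=\Sp_{2g}(\Z)$. For $k_1\geq\cdots\geq k_g\geq0$, let $(\tau_k,W_k)$ be the polynomial representation of $\GL_g(\C)$ of highest weight $k$, and let $S_k$ be the space of $W_k$-valued cusp forms for $\Gamma$ on the Siegel upper half-space $\HH_g$. We begin by recalling the transfer to general linear groups.

\begin{theorem}\label{arthur}
To each $F\in\FF(K)$, of weight $k$, are attached pairwise non-isomorphic self-dual cuspidal automorphic representations $\pi_1,\dots,\pi_r$ of groups $\GL_{n_1}(\A_\Q),\dots,\GL_{n_r}(\A_\Q)$, unramified at all primes and with $n_1+\cdots+n_r=n$, such that:
\begin{itemize}
\item[{\rm (a)}] The multiset $\alpha_{F,\ell}$ is the union of the Satake parameters of the $\pi_i$ at $\ell$. The eigenvalues of the infinitesimal characters of the $\pi_{i,\infty}$, taken together, are $0$ and $\pm(k_j-j)$ for $1\leq j\leq g$.
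\item[{\rm (b)}] The set $\{\pi_1,\dots,\pi_r\}$ determines $F$.
\item[{\rm (c)}] Every element of $\alpha_{F,\ell}$ has absolute value $1$.
\item[{\rm (d)}] For each prime $\pp\mid p$ of $\overline\Q$, there is a continuous representation $r_F:G_\Q\to\GL_n(\overline\Q_p)$, unramified outside $p$, in which a Frobenius element at $\ell\neq p$ has characteristic polynomial $P_{F,\ell}$.
\end{itemize}
\end{theorem}

Parts (a) and (b) are Arthur's classification and multiplicity formula \cite{Ar}, as made explicit in level one in \cite[Chapter 8]{CL} and \cite{Ta}. A general Arthur parameter may contain a summand $\pi[d]$ with $d\geq2$. This would give two eigenvalues in (a) that differ by $1$, which \eqref{weights} excludes. Parts (c) and (d) are the Ramanujan property and the existence of Galois representations for self-dual regular algebraic cusp forms; see \cite[\S8.2]{CL} and the references there. We call the $\pi_i$ the {\it constituents} of $F$.

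\begin{lemma}\label{size}
We have $M(K)\ll K^{g^2+g}$, and $M(K)\gg K^{g^2+g}$ for all sufficiently large $K$.
\end{lemma}

\begin{proof}
By Theorem \ref{arthur}(b), $M(K)$ is the sum of $\dim S_k$ over the weights \eqref{weights}. The space $S_k$ embeds in $H^{g(g+1)/2}(\Gamma,V)$, where $V$ is the representation of $\Sp_{2g}$ of highest weight $(k_j-g-1)_j$; see \cite[Chapter VI, \S5]{FC}. A subgroup of finite index in $\Gamma$ has a finite classifying space, so $\dim S_k\ll\dim V\ll K^{g^2}$. There are at most $K^g$ weights, and the upper bound follows.

For the lower bound, put $d=g(g+1)/2$. The sum $\bigoplus_kW_k$ is the ring of polynomials on $g\times g$ matrices that are invariant under a maximal unipotent subgroup of $\GL_g$ acting on one side. It is a domain of transcendence degree $d$, generated by the spaces $W_{\omega_i}=\wedge^i\C^g$ for $0\leq i\leq g$. Accordingly, the modular forms of all weights form a graded domain $R$ of holomorphic functions on $\HH_g\times{\rm Mat}_g(\C)$.

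Let $Z_0\in\HH_g$ have stabilizer $\{\pm1\}$. The Hodge line bundle is ample on the Baily--Borel compactification. Hence, for a suitable even $m$, the forms of weight $2\omega_i+(m,\dots,m)$ take every value at $Z_0$. These values include $x^2\det^m$ for all $x\in W_{\omega_i}$. We can therefore find $d$ forms whose values at $Z_0$ are algebraically independent. By the Jacobian criterion the same holds at a general point of $\HH_g$, so these forms are algebraically independent over the field of meromorphic functions on $\HH_g$. The fraction field of $R$ also contains the field of Siegel modular functions, which has transcendence degree $d$. Thus $R$ contains $2d=g^2+g$ algebraically independent homogeneous elements.

Now fix a nonzero cusp form $F_0$ whose weight is strictly decreasing and has last entry at least $g+2$; a product of a scalar cusp form with forms as above will do. For a small constant $c>0$ and large $K$, the products of $F_0$ with the monomials of degree at most $cK$ in our $2d$ elements are linearly independent cusp forms whose weights satisfy \eqref{weights}. There are $\gg K^{2d}$ of them.
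\end{proof}

\begin{lemma}\label{integral}
For $F\in\FF(K)$ and $\alpha\in\alpha_{F,\ell}$, the number $\ell^{2gK}\alpha$ is an algebraic integer. Moreover, $G_\Q$ acts on $\FF(K)$, preserving weights, in such a way that $P_{\sigma F,\ell}=\sigma(P_{F,\ell})$ for all $\ell$.
\end{lemma}

\begin{proof}
Let $W_k(\Z)$ be a lattice in $W_k$ stable under ${\rm Mat}_g(\Z)$, and let $\Lambda\subset S_k$ be the group of forms with Fourier coefficients in $W_k(\Z)$. It is known that $\Lambda$ is free of finite rank, that $\Lambda\otimes\C=S_k$, and that the Hecke operators preserve $\Lambda\otimes\Q$; see \cite[Chapters V and VII]{FC}.

For $0\leq i\leq g$, let $T_i$ be the Hecke operator of ${\rm diag}(t,t^{-1})\in\Sp_{2g}(\Q)$, where the diagonal matrix $t$ has $i$ entries equal to $\ell$ and the others equal to $1$. It is a sum of operators
\[
F(Z)\longmapsto\tau_k(D)^{-1}F\bigl((AZ+B)D^{-1}\bigr),
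\]
where $A,B,D$ have entries in $\ell^{-1}\Z$ and $D^{-1}=A^{t}$. Since $\tau_k$ is homogeneous of degree $\sum_jk_j\leq gK$, the map $\ell^{gK}\tau_k(D)^{-1}$ preserves $W_k(\Z)$. So for $F\in\Lambda$, the Fourier coefficients of $\ell^{gK}T_iF$ are sums of elements of $W_k(\Z)$ multiplied by roots of unity. They are also rational. Hence $\ell^{gK}T_i$ preserves $\Lambda$, and its eigenvalues are algebraic integers.

By the integral form of the Satake isomorphism \cite[\S3]{Gr}, each coefficient of $\ell^{g(g+1)/2}P_{F,\ell}$ is the eigenvalue on $F$ of a fixed $\Z$-linear combination of the $T_i$. As $g(g+1)/2\leq gK$, the polynomial $\ell^{2gK}P_{F,\ell}$ has integral coefficients, which gives the first claim. The second follows by letting $G_\Q$ act on $\Lambda\otimes\overline\Q$.
\end{proof}

\section{Linear independence of eigenforms on Hecke operators of polynomial size}

If $\pi$ and $\pi'$ are constituents of members of $\FF(K)$, we write $L(s,\pi\times\pi')$ for the product of the Rankin--Selberg Euler factors at the primes $\ell\nmid N$. We use the following standard facts (see \cite[\S\S5.2 and 5.12]{IK} or \cite{Br}). This function is holomorphic for ${\rm Re}(s)>0$, except for a simple pole at $s=1$ when $\pi\cong\pi'$. Moreover, by Theorem \ref{arthur}(a), its analytic conductor is $K^{O(1)}$. The convexity bound therefore gives
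\begin{equation}\label{convex}
(s-1)^{\delta(\pi,\pi')}L(s,\pi\times\pi')\ll(K+|s|)^{O(1)}\qquad\Bigl(\frac1{2n}\leq{\rm Re}(s)\leq2\Bigr),
\end{equation}
where $\delta(\pi,\pi')$ is $1$ if $\pi\cong\pi'$ and $0$ otherwise.

Fix a smooth function $\phi\geq0$, supported in $[1/2,1]$ and with integral $1$. Its Mellin transform $\widehat\phi(s)=\int\phi(x)x^{s-1}dx$ is entire, decays rapidly in vertical strips, and satisfies $\widehat\phi(1)=1$.

We first need lower bounds at $s=1$. They are due to Brumley \cite{Br}, whose argument is short in our setting.

\begin{lemma}\label{edge}
Let $\pi$ be a constituent of some $F\in\FF(K)$. Then $|\Res_{s=1}L(s,\pi\times\pi)|\geq K^{-O(1)}$. If $\pi'$ is a different constituent of $F$, then also $|L(1,\pi\times\pi')|\geq K^{-O(1)}$.
\end{lemma}

\begin{proof}
Let $\Pi$ be either $\pi$ or $\pi\boxplus\pi'$, of rank $d\leq n$, and write $L(s,\Pi\times\Pi)=\sum a_mm^{-s}$. By Cauchy's identity, $a_m=\sum_{m(\mu)=m}s_\mu(\Pi)^2$, where $s_\mu(\Pi)$ is formed from the Satake parameters of $\Pi$. These parameters are permuted by $\alpha\mapsto\alpha^{-1}=\overline\alpha$, so $s_\mu(\Pi)$ is real and $a_m\geq0$. Furthermore, $a_{u^d}\geq1$ for every $u$ prime to $N$, because the Schur polynomial of a rectangular partition with $d$ rows is a power of the determinant. Hence $\sum a_m\phi(m/Y)\gg Y^{1/n}$ for all large $Y$.

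On the other hand, Mellin inversion and \eqref{convex} give
\[
\sum_ma_m\phi(m/Y)=\Res_{s=1}\Bigl(L(s,\Pi\times\Pi)\widehat\phi(s)Y^s\Bigr)+O\bigl(K^{O(1)}Y^{1/(2n)}\bigr).
\]
If $Y$ is a sufficiently large fixed power of $K$, the residue must therefore have absolute value at least $1$. For $\Pi=\pi$ this is the first claim.

For $\Pi=\pi\boxplus\pi'$, put $L(s)=L(s,\pi\times\pi')$ and
$h(s)=(s-1)^2L(s,\pi\times\pi)L(s,\pi'\times\pi')\widehat\phi(s)Y^s$.
The residue equals
\[
(hL^2)'(1)=L(1)\bigl(h'(1)L(1)+2h(1)L'(1)\bigr).
\]
By \eqref{convex} and Cauchy's estimate, the second factor has absolute value at most $K^{O(1)}$. The second claim follows.
\end{proof}

We now prove Theorem \ref{indep}. Let $F,F'\in\FF(K)$ have constituents $\pi_1,\dots,\pi_r$ and $\pi'_1,\dots,\pi'_{r'}$. Cauchy's identity gives
\[
L(s,F\times F'):=\prod_{a,b}L(s,\pi_a\times\pi'_b)=\sum_\mu\frac{s_\mu(F)s_\mu(F')}{m(\mu)^s},
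\]
and the series converges absolutely for ${\rm Re}(s)>1$ by Theorem \ref{arthur}(c). The order of the pole at $s=1$ is at most the number of constituents that $F$ and $F'$ have in common. If $F'\neq F$, this number is at most $r-1$. Indeed, if every $\pi_a$ were a constituent of $F'$, then the two sets of constituents would be equal, since both have total rank $n$, and this contradicts Theorem \ref{arthur}(b). If $F'=F$, then Lemma \ref{edge} shows that
\[
\kappa_F:=\lim_{s\to1}(s-1)^rL(s,F\times F)
\]
satisfies $|\kappa_F|\geq K^{-O(1)}$.

Distinct forms need not be orthogonal, as they may share constituents. We deal with this by using a weight function that detects only poles of order at least $r$. Let $\phi_r=(-x\frac d{dx}-1)^{r-1}\phi$. This function is supported in $[1/2,1]$, and its Mellin transform is $(s-1)^{r-1}\widehat\phi(s)$. With $r$ still denoting the number of constituents of $F$, set
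\[
C(F,F')=\sum_\mu\phi_r\Bigl(\frac{m(\mu)}Y\Bigr)s_\mu(F)s_\mu(F')
=\frac1{2\pi i}\int_{(2)}(s-1)^{r-1}L(s,F\times F')\widehat\phi(s)Y^s\,ds.
\]
The integrand is holomorphic at $s=1$ unless $F'=F$. Moving the contour to ${\rm Re}(s)=1/2$ and applying \eqref{convex}, we obtain
\[
C(F,F')=\begin{cases}\kappa_FY+O(K^{O(1)}Y^{1/2})&\text{if }F'=F,\\ O(K^{O(1)}Y^{1/2})&\text{otherwise.}\end{cases}
\]
Take $Y=K^B$. By Lemma \ref{size}, if $B$ is large enough then the square matrix $C$ is strictly diagonally dominant, and hence invertible. But each row of $C$ is a linear combination of the vectors $(s_\mu(F'))_{F'}$ with $m(\mu)\leq Y$. The matrix $(s_\mu(F'))_{F',\,m(\mu)\leq Y}$ therefore has rank $M(K)$, which proves Theorem \ref{indep}.

\section{Bounding the number of congruences on average over $p$}

We now deduce Theorem \ref{average}. We construct a single nonzero integer, of controlled size, that is divisible by $p^{M(K)-M_p(K)}$ for every prime $p$.

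Write $M=M(K)$, which we may assume is positive, and put $e=2gK+1$. By Theorem \ref{indep}, there are indices $\mu_1,\dots,\mu_M$, with $m_j:=m(\mu_j)\leq K^B$, such that the $M\times M$ matrix $U$ with entries
\[
u_j(F)=m_j^e\,s_{\mu_j}(F)=\prod_\ell s_{\mu_{j,\ell}}(\ell^e\alpha_{F,\ell})\qquad(F\in\FF(K),\ 1\leq j\leq M)
\]
is invertible. By Lemma \ref{integral}, these entries are algebraic integers, and $G_\Q$ permutes the rows of $U$. It follows that $G=U^tU$ has entries in $\Z$, and that $\det G=(\det U)^2$ is a nonzero integer.

\begin{lemma}\label{divis}
For every prime $p$, the integer $\det G$ is divisible by $p^{M-M_p(K)}$.
\end{lemma}

\begin{proof}
If $p\nmid m_j$, then $u_j(F)$ is a polynomial over $\Z$ in the coefficients of the $P_{F,\ell}$ with $\ell\nmid Np$. If $p\mid m_j$, then $u_j(F)\equiv0\pmod\pp$ for every $F$, because our choice of $e$ makes each element of $p^e\alpha_{F,p}$ divisible by $p$. Thus the row of $U$ indexed by $F$ depends modulo $\pp$ only on the sequence $(P_{F,\ell}\bmod\pp)_{\ell\nmid Np}$.

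Hence $U\bmod\pp$ has at most $M_p(K)$ distinct rows, and $G\bmod p$ has rank at most $M_p(K)$. At least $M-M_p(K)$ elementary divisors of $G$ are therefore divisible by $p$.
\end{proof}

It remains to bound $\det G$. The Schur polynomial $s_{\mu_\ell}$ is the character of a subrepresentation of $(\C^n)^{\otimes|\mu_\ell|}$. So Theorem \ref{arthur}(c) gives $|s_\mu(F)|\leq\prod_\ell n^{|\mu_\ell|}\leq m(\mu)^n$, and thus $|\det U|\leq M!\,K^{B(e+n)M}$. By Lemmas \ref{divis} and \ref{size},
\[
\sum_p(M-M_p(K))\log p\leq\log|\det G|\leq2M\log M+2B(e+n)M\log K\ll MK\log K.
\]
This proves Theorem \ref{average}.

\begin{remark}{\em
It would not be enough to know that any two members of $\FF(K)$ are distinguished by a small Hecke operator, which is what effective multiplicity one provides. The discriminant of a single separating operator is a product over all pairs of forms, and using it would cost a further factor of $M(K)$. Linear independence is what avoids this loss.}
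\end{remark}

\section{Counting eigensystems and Galois representations modulo $p$}

Let $K$ be large and let $X\geq K$. Call a prime $p\in(X,2X]$ {\it good} if $M_p(K)\geq M(K)/2$. By Theorem \ref{average},
\begin{equation}\label{good}
\#\{p\in(X,2X]:p\text{ is not good}\}\ll\frac{K\log K}{\log X}\leq K.
\end{equation}

\subsection{Proof of Theorem \ref{main}}

We gain one more factor of $p$ by twisting.

\begin{lemma}\label{twist}
If $N\geq3$ and $p\nmid2N$, then $\NN(g,N,p)\geq\frac12(p-1)M_p(K)$.
\end{lemma}

\begin{proof}
Each $F\in\FF(K)$ can be scaled so that its Fourier coefficients are $\pp$-integral and do not all vanish modulo $\pp$. Its reduction, viewed in level $N$, is then a mod $p$ eigenform. The eigenvalues of the double cosets of similitude $1$ determine $P_{F,\ell}\bmod\pp$ for all $\ell\nmid Np$. We thus obtain $M_p(K)$ systems that differ already on these double cosets.

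By \cite[Theorem 1.1]{Gh1}, the systems counted by $\NN(g,N,p)$ are exactly those that occur in mod $p$ algebraic modular forms of level $N$ and arbitrary weight on $H=\GU_g(\mathcal B)$, where $\mathcal B$ is the quaternion algebra over $\Q$ ramified at $p$ and $\infty$. Rational points of $H$ have positive similitude. Hence the character
\[
H(\A_f)\longrightarrow\A_f^\times/\Q_{>0}=\widehat\Z^\times\longrightarrow\F_p^\times
\]
induced by the similitude is a nowhere vanishing algebraic modular form. Multiplying an eigenform by a suitable power of it, we may multiply the eigenvalue of every double coset of similitude $\ell^a$ by $\ell^{aj}$, for any chosen $j$.

These twists do not change the eigenvalues in similitude $1$. The scalar matrix $\ell$ has similitude $\ell^2$ and a nonzero eigenvalue. Taking $\ell$ to be a primitive root modulo $p$, we see that the twists with $0\leq j<(p-1)/2$ are distinct.
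\end{proof}

By Lemmas \ref{size} and \ref{twist}, every good prime satisfies $\NN(g,N,p)\gg pK^{g^2+g}$. For part (a), take
\begin{equation}\label{choice}
K=\lfloor X/(\log X)^{1+\eta}\rfloor,\qquad\eta=\frac{\epsilon}{2(g^2+g)}.
\end{equation}
For large $X$, every good prime then satisfies the stated bound, and by \eqref{good} only $o(X/\log X)$ primes in $(X,2X]$ fail to be good. For part (b), take $K=\lfloor X^{1-\delta}\rfloor$. In each case, summing over dyadic intervals completes the proof.

\subsection{Proof of Theorem \ref{galois}}

For the rest of the paper we take $N=1$, and we let $\omega$ denote the mod $p$ cyclotomic character. Let $\overline r_F$ be the semisimplified reduction of the representation in Theorem \ref{arthur}(d). By the theorems of Chebotarev and Brauer--Nesbitt, there are exactly $M_p(K)$ distinct $\overline r_F$.

Each of them has trivial determinant. Hence $\overline r_F\otimes\omega^j$ determines $nj\bmod(p-1)$, so it arises from at most $n$ pairs $(\overline r_F,\,j\bmod(p-1))$. We obtain at least $(p-1)M_p(K)/n$ semisimple representations unramified outside $p$. Choosing $K$ as in \eqref{choice} proves Theorem \ref{galois}.

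\section{Specializing to genus $2$, and irreducible symplectic representations}

Let $g=2$, and let $F\in\FF(K)$ have weight $k$. The integer $w=k_1+k_2-3$ is odd, since $-1\in\Gamma$ forces $k_1+k_2$ to be even. We use the following three known results.

First, there is a continuous representation $\rho_F:G_\Q\to\GSp_4(\overline\Q_p)$, unramified outside $p$, whose similitude character $\nu$ is the $w$th power of the cyclotomic character. Up to semisimplification, $\wedge^2\rho_F\otimes\nu^{-1}=1\oplus r_F$. At $p$, the representation $\rho_F$ is crystalline with Hodge--Tate weights
\begin{equation}\label{ht}
0,\quad k_2-2,\quad k_1-1,\quad w,
\end{equation}
where the cyclotomic character has weight $1$. See \cite{We} and \cite[\S2.7]{BCGP}. We write $\overline\rho_F$ for its semisimplified reduction.

Second, suppose that $w\leq p-2$. By Fontaine--Laffaille theory \cite{FL}, the determinant of a $d$-dimensional subrepresentation of $\overline\rho_F$ agrees on inertia at $p$ with $\omega^a$, where $a$ is a sum of $d$ of the four numbers \eqref{ht}. Being unramified outside $p$, this determinant equals $\omega^a$.

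Third, by Khare's proof of Serre's conjecture in level one \cite{Kh1}, there are $O(p^3)$ odd semisimple representations $G_\Q\to\GL_2(\overline\F_p)$ unramified outside $p$. Twisting by powers of $\omega$ permutes the $(p-1)/2$ possible determinants transitively, so there are $O(p^2)$ with any given determinant.

We will show that a reducible $\overline\rho_F$ is either accounted for by this last bound or detected by a congruence. With $e=4K+1$ as in Section 4, put
\[
Q_{F,\ell}(T)=\prod_{\alpha\in\alpha_{F,\ell}}(T-\ell^e\alpha),\qquad
\theta(F)=\prod_{j\in\{k_1-1,\,k_2-2\}}(2^j-1)\,Q_{F,2}(2^{e+j}).
\]
By Lemma \ref{integral} and Theorem \ref{arthur}(c), $\theta(F)$ is a nonzero algebraic integer, and $|\theta(F)|\leq2^{O(K)}$.

\begin{lemma}\label{dichotomy}
Let $p>2K$, and suppose that $\overline\rho_F$ is reducible. Then either $\theta(F)\equiv0\pmod\pp$, or $\overline\rho_F=\sigma_1\oplus\sigma_2$ with $\sigma_1,\sigma_2$ two-dimensional of determinant $\omega^w$.
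\end{lemma}

\begin{proof}
We have $\overline\rho_F\cong\overline\rho_F^\vee\otimes\omega^w$. If $\overline\rho_F$ were the sum of a character $\chi$ and an irreducible representation of dimension $3$, then $\chi^2=\omega^w$, which is impossible because $w$ is odd. So we may write $\overline\rho_F=\sigma_1\oplus\sigma_2$ with both summands two-dimensional.

Now $\det\sigma_1=\omega^a$, where $a$ is a sum of two of the numbers \eqref{ht}. If $a=w$, then $\det\sigma_2=\omega^w$ as well, since $\det\overline\rho_F=\omega^{2w}$. Otherwise $j=|a-w|$ equals $k_1-1$ or $k_2-2$, and $\omega^{a-w}$ is a constituent of $1\oplus\overline r_F$. The roots of $P_{F,2}$ are permuted by inversion, so $2^j$ is a root of $(T-1)P_{F,2}(T)$ modulo $\pp$. Thus $\theta(F)\equiv0\pmod\pp$.
\end{proof}

\begin{lemma}\label{rare}
Let $E_p$ be the number of distinct $\overline r_F$ with $F\in\FF(K)$ and $\theta(F)\equiv0\pmod\pp$. Then $\sum_pE_p\log p\ll KM(K)$.
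\end{lemma}

\begin{proof}
Fix a weight $k$. Let $\mathbb T_k$ be the ring of functions on the eigenforms of weight $k$ that is generated by the coefficients of all the $Q_{F,\ell}$. By Lemma \ref{integral}, these functions are $G_\Q$-equivariant and their values are algebraic integers. Hence $\mathbb T_k$ is a free $\Z$-module of rank at most $\dim S_k$.

The function $\theta$ lies in $\mathbb T_k$, and the eigenvalues of multiplication by $\theta$ are among the numbers $\theta(F)$. So $\mathbb T_k/(\theta)$ is finite, of order at most $2^{O(K\dim S_k)}$. The number of ring homomorphisms $\mathbb T_k/(\theta)\to\overline\F_p$ is at most $\dim_{\F_p}\mathbb T_k/(\theta,p)$, and hence at most the $p$-adic valuation of this order. Each $F$ of weight $k$ with $\theta(F)\equiv0\pmod\pp$ gives such a homomorphism, which determines $\overline r_F$. Summing over $p$ and $k$ proves the lemma.
\end{proof}

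Now choose $K$ as in \eqref{choice}, with $X$ large. By \eqref{good} and Lemma \ref{rare}, all but $O(K)$ primes $p\in(X,2X]$ satisfy both $M_p(K)\geq M(K)/2$ and $E_p\leq M(K)/8$. Fix such a prime. There are $O(p^5)$ pairs $(\sigma_1,\sigma_2)$ as in Lemma \ref{dichotomy}, and each pair determines $\overline r_F$. Since $M(K)\gg K^6$, we have $p^5=o(M(K))$. We can therefore choose at least $M(K)/4$ forms $F$ such that the $\overline r_F$ are distinct and the $\overline\rho_F$ are irreducible.

An irreducible reduction of a symplectic representation is symplectic. So for these $F$, and every $j\bmod(p-1)$, the representation $\overline\rho_F\otimes\omega^j$ is irreducible and symplectic, with odd similitude character $\omega^{w+2j}$.

A given representation $\rho$ arises from at most four such pairs $(F,j)$. Indeed, $\psi=\omega^{w+2j}$ is one of the two powers of $\omega$ whose square is $\det\rho$. Given $\psi$, the semisimplification of $\wedge^2\rho\otimes\psi^{-1}$ determines $\overline r_F$, and hence $F$; this leaves two possibilities for $j$. We have thus found at least
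\[
\frac{(p-1)M(K)}{16}\gg\frac{p^7}{(\log p)^{6+\epsilon/2}}
\]
representations of the required kind. This proves Theorem \ref{irred}.

\begin{remark}{\em
For $g\geq3$ we do not prove that the representations in Theorem \ref{galois} can be taken to be irreducible. The argument above would require upper bounds on the number of mod $p$ representations of smaller dimension, and in dimension $2$ these came from Serre's conjecture.}
\end{remark}

\end{document}
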